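\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tu}{\widetilde u}
\newcommand{\tv}{\widetilde v}
\newcommand{\eps}{\varepsilon}

\title[Stable type II blow-up]{Universality and stability of type II blow-up for the focusing wave equation with an inverse-square potential in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

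\begin{document}

\begin{abstract}
We study the equation
$$\partial_t^2u-\Delta u+\frac{\alpha}{|x|^2}u=|u|^{p-1}u,\qquad x\in\R^3,\quad -\tfrac14<\alpha<0,$$
for energy-supercritical powers at which the singular steady state exists and is strictly linearly stable. We prove, with no a priori bound, that every non-global radial solution forms a type II singularity at the origin, where it equals one rescaled steady state plus a bounded function. Generically the rate is a universal power, and this blow-up is stable under all small smooth perturbations, without symmetry. The transition occurs at the Joseph--Lundgren exponent: from the energy-critical power up to that exponent, such bubbling is unstable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider the focusing wave equation with an attractive inverse-square potential,
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u+\frac{\alpha}{r^2}u=|u|^{p-1}u,\qquad r=|x|,\quad x\in\R^3, \tag{NLWp}
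\end{equation}
where $-\frac14<\alpha<0$ and $p\ge5$. Put
$$\beta=\sqrt{1+4\alpha},\qquad \sigma=\frac{1-\beta}2,\qquad m=\frac2{p-1}.$$
Because of the potential, even linear waves typically behave like $r^{-\sigma}$ at the origin. The equation is invariant under the scaling
$$u_\theta(t,x)=\theta^mu(\theta t,\theta x).$$
It is energy-critical for $p=5$ and energy-supercritical for $p>5$.

Suppose that $\sigma<m$, that is, $p<p_*:=\frac{5-\beta}{1-\beta}$. Then \eqref{NLW} has the singular steady state
$$u_*(r)=A^{\frac1{p-1}}r^{-m},\qquad A=m(1-m)+\alpha>0.$$
It also has a positive radial steady state $Q$ with $Q\approx r^{-\sigma}$ near the origin, unique up to scaling. For $p=5$ this is the ground state. The linearized operator at $u_*$ is $-\Delta-\kappa r^{-2}$ with $\kappa=pA-\alpha$. One has $\kappa<\frac14$ exactly when $p>p_{JL}$, where the Joseph--Lundgren exponent $p_{JL}\in(5,p_*)$ is the unique root $p>5$ of
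$$p(p-5)^2=\beta^2(p-1)^3.$$
These steady states and their stability were studied by Moroz and Van Schaftingen \cite{MV}. For $p_{JL}<p<p_*$ we define
$$\gamma=\frac{1-\sqrt{1-4\kappa}}2\in\Big(m,\frac12\Big),\qquad a=\gamma-m\in\Big(0,\frac12\Big),$$
and we normalize $Q$ by $u_*-Q\sim r^{-\gamma}$ as $r\to\infty$; see Appendix \ref{app}.

Two kinds of singularities are known for focusing wave equations. The first develops at the self-similar scale $T-t$. Its model is ODE blow-up, which is stable when $\alpha=0$ \cite{DS}. In the second, called type II, a steady state concentrates at a scale much smaller than $T-t$, while the energy norm stays bounded near the singular point.

For the energy-critical equation without potential, type II solutions were constructed by Krieger, Schlag and Tataru \cite{KST}, and later in \cite{KS,HR,Jen}. Wang \cite{Wang}, whose paper is our starting point, constructed them for \eqref{NLW} with $p=5$ and $-\frac3{16}<\alpha<\frac{15}4$, and examined how the potential affects the construction. Radial energy-critical solutions that stay bounded in the energy space resolve into solitons \cite{DKM13,JL}; see \cite{LMZ} for certain $\alpha\ne0$. In the supercritical case, radial solutions with $\alpha=0$ and bounded critical norm scatter \cite{DKM14}, and Collot \cite{Col} constructed type II solutions in dimensions $d\ge11$.

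Wherever their stability has been decided, these scalar type II solutions are exceptional. Near the ground state they lie on a threshold hypersurface \cite{KN,KNS}. Collot's solutions form manifolds of codimension at least two, and the analogous supercritical wave maps \cite{GIN18} also have positive codimension. Stable bubbling is known for energy-critical wave maps, in equivariant classes \cite{RS,RR} and, for certain solutions of finite regularity, without symmetry \cite{KMS}. Among parabolic problems, type II blow-up is non-generic for the radial supercritical heat equation \cite{MM}, but it can be stable for the corotational harmonic map flow \cite{GIN19}.

We show that the inverse-square potential can reverse this picture for the scalar wave equation. For $p_{JL}<p<p_*$, type II blow-up is the only way in which a radial solution can end at the origin, and it is stable.

We first fix the notion of solution. The data $\bu=(u_0,u_1)$ belong to $X=C_b^3(\R^3)\times C_b^2(\R^3)$, and $u_L\in C^2$ is the solution of $\Box u_L=0$ with these data, where $\Box=\partial_t^2-\Delta$. Set
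$$F(u)=F(r,u)=-\frac{\alpha}{r^2}u+|u|^{p-1}u,\qquad Gf(t,x)=\int_{|x-y|\le t}\frac{f(t-|x-y|,y)}{4\pi|x-y|}\,dy,$$
$$D(\tau,R)=\{0\le t\le\tau,\ t+r\le R\},\qquad \Gamma_R=D(R,R).$$
A \emph{solution} on $D(\tau,R)$ is a function that is continuous for $r\neq0$ and satisfies $|u|\lesssim1+r^{-m}$ and $u=u_L+GF(u)$. It is \emph{regular} if $|u|\lesssim 1+r^{-s}$ for some $s<m$. Regular solutions exist locally, are unique, and have locally finite energy (Section \ref{sec:trunc}). Let
$$T=T(\bu)=\sup\{R:\text{there is a regular solution on }\Gamma_R\}\in(0,\infty].$$
Thus $T=\infty$ means that the solution exists on all of $[0,\infty)\times\R^3$.

\begin{definition}\label{def}
Let $p_{JL}<p<p_*$. We denote by $\cB$ the set of $\bu\in X$ with $T<\infty$ for which there are $\delta,\eps_0>0$, $\iota\in\{\pm1\}$, $c\ge0$ and a positive continuous function $\lambda$ with the following properties. The solution extends to $D(T,T+\delta)$ and is regular on $D(\tau,T+\delta)$ for each $\tau<T$. The pair $(u,\partial_tu)(t)$ is bounded in $H^1\times L^2(\{r<\delta\})$. Finally,
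\begin{gather}
\sup_{T-\delta\le t<T,\ 0<r\le\delta}\big|u(t,x)-\iota\,\lambda(t)^mQ(\lambda(t)r)\big|<\infty,\label{profile}\\
\lambda(t)^{-a}=c\,(T-t)+O\big((T-t)^{1+\eps_0}\big).\label{rate}
\end{gather}
We denote by $\cO$ the subset of $\cB$ on which $c>0$, so that $\lambda(t)\sim(c(T-t))^{-1/a}$.
\end{definition}

The function $\lambda$ is determined by \eqref{profile}; see Lemma \ref{lem:order}. Since $a<\frac12$, \eqref{rate} gives $\lambda^{-1}=o((T-t)^2)$.

\begin{theorem}[main theorem]\label{thm:main}
Let $-\frac14<\alpha<0$ and $p_{JL}<p<p_*$.
\begin{enumerate}
\item[(a)] \emph{Classification.} If $\bu\in X$ is radial, then either $T=\infty$ or $\bu\in\cB$. If $T=\infty$ and $\bu$ is radial with compact support, then $\sup_xr^m|u(t,x)|\lesssim t^{m-\frac12}\to0$ as $t\to\infty$.
\item[(b)] \emph{Stability without symmetry.} The set $\cO$ is open in $X$, and $T$, $c$ and $\iota$ are continuous on it.
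\item[(c)] \emph{Genericity.} For every $\bu\in X$, the set of $\eps\in\R$ with $(u_0+\eps,u_1)\in\cB\setminus\cO$ has measure zero. If $\bu\in\cB$, then $(u_0+\iota\eps,u_1)\in\cO$ for almost every small $\eps>0$. In particular, the radial elements of $\cO$ are open and dense among all radial data with $T<\infty$.
\item[(d)] \emph{Examples.} The set $\cO$ contains $(u_0,0)$ for every constant $u_0\ne0$. It also has an open subset, containing smooth compactly supported data, for which the solution exists on $[0,T]\times\R^3$ and has $(T,0)$ as its only singularity.
\end{enumerate}
\end{theorem}

The exponent $p_{JL}$ cannot be lowered, even for a much weaker notion of bubbling.

\begin{theorem}\label{thm:sharp}
Let $-\frac14<\alpha<0$ and $5\le p<p_{JL}$. Let $\cB'$ be the set of $\bu\in X$ with $T<\infty$ such that, as $t\to T$,
$$\lambda(t)^{-m}u\big(t,x/\lambda(t)\big)\to\pm Q\quad\text{locally uniformly in }\R^3\setminus\{0\}$$
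for some $C^1$ function $\lambda\to\infty$ with $(1/\lambda)'\to0$. Then for every $\bu\in X$, the set of $\eps\in\R$ with $(u_0+\eps,u_1)\in\cB'$ has measure zero. In particular $\cB'$ has empty interior.
\end{theorem}

\begin{remark}[on the range of parameters]
The hypothesis of Theorem \ref{thm:main} reads
$$\frac{(p-5)^2}{(p-1)^2}<1+4\alpha<\frac{p(p-5)^2}{(p-1)^3}.$$
Every attractive potential above the Hardy constant admits an interval of powers, and every $p>5$ admits an interval of potentials. The latter interval is short. For $p=7$ it is $-\frac29<\alpha<-\frac{47}{216}$, and $\alpha=-\frac{148}{675}$ gives the stable rate $\lambda\approx(T-t)^{-15}$.
\end{remark}

\begin{remark}[on the mechanism]
The function $(T-t)r^{-\gamma}$ solves the linearized equation at $u_*$. Matching it with the tail $\lambda^{-a}r^{-\gamma}$ of the bubble, in the manner of Herrero and Vel\'azquez \cite{HV}, predicts \eqref{rate}. This is compatible with $\lambda^{-1}\ll T-t$ only if $a<1$. In Collot's setting the corresponding exponent exceeds $2$, so $\lambda^{-a}$ must vanish to higher order. Here a simple zero suffices.
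\end{remark}

\begin{remark}[on the scope]
To our knowledge, Theorem \ref{thm:main} gives the first open set of type II solutions of a scalar focusing wave equation. Part (a) describes the point at which the solution ends on the axis $r=0$. It does not exclude other singularities, such as ODE blow-up on a sphere, outside the backward cone of that point. Without symmetry, we characterize $\cB$ by the pointwise condition \eqref{H} below. We do not treat $p=p_{JL}$, and we do not determine the exact rate when $c=0$.
\end{remark}

The proof has the following steps.
\begin{itemize}
\item[Step 1.] We truncate the nonlinearity so that its derivative stays below the Hardy potential. The truncated equation is solved globally by a contraction, and its solution is Lipschitz along the orbits of the scaling group.
\item[Step 2.] Using $r$ as the evolution variable, we show that every radial solution satisfies $|u|<u_*$ in the upper part of the cone. Hence it solves a truncated equation up to the singularity.
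\item[Step 3.] At each time, the truncated solution satisfies the stationary integral equation up to a bounded error. We deduce that it is a radial steady state plus a bounded function.
\item[Step 4.] A H\"older estimate for the scaling derivative gives \eqref{rate} with uniform constants, and stability follows.
\item[Step 5.] A Hopf-type lemma shows that $c=0$ forces $T$ to have an infinite one-sided derivative along a line in $X$. This can happen only on a null set.
\end{itemize}

In contrast with \cite{KST,Wang,Col}, we use no approximate solution and no spectral transform. Several ingredients are classical: the positivity of $G$, as in John \cite{John}; the exchange of $t$ and $r$ in one space dimension; instability through convexity \cite{KaS}; and almost everywhere differentiability in a parameter, as in Struwe's monotonicity trick \cite{Str}.

Sections \ref{sec:trunc}--\ref{sec:pert} carry out these steps. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. We use the following notation.
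\begin{itemize}
\item $\mu=-\alpha$ and $k_s=s(1-s)$, so that $\mu=k_\sigma$ and $\kappa=k_\gamma$. Also $w_s=1+r^{-s}$.
\item $F'(u)=\mu r^{-2}+p|u|^{p-1}$ is the derivative of $F$ in $u$.
\item $\cN f=(4\pi|x|)^{-1}*f$, so that $\cN(r^{-2-s})=r^{-s}/k_s$ for $0<s<1$.
\item $f^\theta(t,x)=\theta^{m+2}f(\theta t,\theta x)$, so that $(Gf)_\theta=G(f^\theta)$.
\item $S=t\partial_t+x\cdot\nabla+m$ generates the scaling. A bar denotes the spherical mean.
\end{itemize}

\section{The truncated equation}\label{sec:trunc}

In this section we assume only that $5\le p<p_*$.

\begin{lemma}\label{lem:lin}
Let $0<b<s\le\frac12$, and let $0\le V\le k_br^{-2}+M$ on $D(\tau,R)$, where $\tau<\infty$ and $R\le\infty$. If $|g|\le w_s$, then the equation $z=g+G(Vz)$ has a unique solution with $|z|\lesssim w_{1/2}$. It is given by the Neumann series and satisfies $|z|\le C(b,s,M,\tau)w_s$. Moreover $y\le z$ whenever $|y|\lesssim w_{1/2}$ and $y\le g+G(Vy)$.
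\end{lemma}

\begin{proof}
For $f=f(x)\ge0$ we have $G(e^{\Lambda t}f)\le e^{\Lambda t}(\Lambda^2-\Delta)^{-1}f$. Fix $q\in(k_b/k_s,1)$. If $\Lambda$ is large, then
$$(k_br^{-2}+M)w_s\le q\,(k_sr^{-2-s}+\Lambda^2w_s)=q\,(\Lambda^2-\Delta)w_s.$$
Thus $z\mapsto G(Vz)$ is a positive operator of norm at most $q$ for the norm $\sup|z|/(e^{\Lambda t}w_s)$. Use this for the given $s$ and for $s=\frac12$.
\end{proof}

For $\sigma<b<\frac12$ and $M\ge0$, define $F_{b,M}$ by
$$F_{b,M}(0)=0,\qquad F_{b,M}'(u)=\min\{F'(u),\,k_br^{-2}+M\}.$$
Then $F_{b,M}(u)=F(u)$ wherever
\begin{equation}\label{inactive}
F'(u)\le k_br^{-2}+M.
\end{equation}

\begin{lemma}\label{lem:trunc}
For $\bu\in X$, the equation $\tu=u_L+GF_{b,M}(\tu)$ has a unique solution on $[0,\infty)\times\R^3$ that is $O(w_{1/2})$ on bounded time intervals. It is continuous for $r\ne0$. For $b<s\le\frac12$ the following hold.
\begin{enumerate}
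\item[(i)] On bounded time intervals, $|\tu-\tv|\lesssim\|\bu-\bv\|_X\,w_s$.
\item[(ii)] On each $\Gamma_R$, $|\tu_\theta-\tu|\lesssim\|\bu\|_X(1-\theta)r^{-s}$ for $\frac12\le\theta\le1$.
\item[(iii)] $(\tu,\partial_t\tu)\in C([0,\infty);H^1_{\rm loc}\times L^2_{\rm loc})$.
\item[(iv)] A solution of \eqref{NLW} on $D(\tau,R)$ that satisfies \eqref{inactive} equals $\tu$ there. Conversely, if $\tu$ satisfies \eqref{inactive} on $D(\tau,R)$, then it solves \eqref{NLW} there.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation is a contraction for the norm in the proof of Lemma \ref{lem:lin}. This gives existence, uniqueness, (i) and (iv).

The function $\tu_\theta$ solves the same equation with $u_L$ and $M$ replaced by $(u_L)_\theta$ and $\theta^2M$. We have $(u_L)_\theta-u_L=O(1-\theta)$ on $\Gamma_R$, and $|F_{b,M}(u)-F_{b,M'}(u)|\le|M-M'||u|$. So Lemma \ref{lem:lin} gives (ii).

For (iii), take $s<\frac12$ and let $f$ be $F_{b,M}(\tu)$ times a cutoff in $x$ that equals $1$ on a large ball. By (i) and (ii), both $f$ and the distribution $(t\partial_t+x\cdot\nabla)f$ are $O(r^{-2-s})$. Write $f=f_1+f_2$ with $f_1=\chi(r/t)f$, where $\chi$ is a smooth compactly supported function equal to $1$ near $0$. Then $\|f_2(t)\|_{L^2}\lesssim t^{-\frac12-s}$. From
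$$t\partial_tf_1=(t\partial_t+x\cdot\nabla)f_1+3f_1-\operatorname{div}(xf_1)$$
and $L^{6/5}\subset\dot H^{-1}$ we get $\|f_1\|_{\dot H^{-1}}+t\|\partial_tf_1\|_{\dot H^{-1}}\lesssim t^{\frac12-s}$. Hence $f_2\in L^1_tL^2$ and $f_1\in W^{1,1}_t\dot H^{-1}$ on bounded time intervals. Now (iii) follows from Duhamel's formula, after an integration by parts in time in the term containing $f_1$.
\end{proof}

\begin{lemma}\label{lem:local}
Regular solutions on $D(\tau,R)$ are unique. Suppose that $R=0$, or that $\bu$ has a regular solution on $\Gamma_R$. Then there are $R'>R$, $s<m$ and $C$ such that every $\bv$ near $\bu$ has a solution on $\Gamma_{R'}$ with $|v|\le Cr^{-s}$ and $|v-u|\le C\|\bv-\bu\|_Xr^{-s}$. In particular, $T$ is positive and lower semicontinuous.
\end{lemma}

\begin{proof}
Fix $\sigma<b<s<m$. A regular solution satisfies $r^2F'(u)\to\mu<k_b$ uniformly as $r\to0$. It therefore satisfies \eqref{inactive} with $M-1$ in place of $M$, if $M$ is large. This gives uniqueness and $u=\tu$ on $\Gamma_R$.

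For $\bv$ near $\bu$, Lemma \ref{lem:trunc}(i) shows that $\tv$ satisfies \eqref{inactive} on $\Gamma_{R+1}\cap\{r\le r_1\}$ for some fixed $r_1>0$. By continuity it also does so on $\Gamma_{R'}\cap\{r\ge r_1\}$, if $R'-R$ and $\|\bv-\bu\|_X$ are small. Apply Lemma \ref{lem:trunc}(iv).
\end{proof}

\section{An a priori bound for radial solutions}

From here to the end of Section \ref{sec:proof} we assume that $p_{JL}<p<p_*$.

\begin{proposition}\label{prop:apriori}
Let $\bu\in X$ be radial. Then $|u|<u_*$ on $\{0<r\le t,\ t+r<T\}$. If $u_1=0$, this holds on all of $\{t\ge0,\ r>0,\ t+r<T\}$.
\end{proposition}

\begin{proof}
Fix $R<T$. Since $u$ is regular, $|u|<u_*$ near the axis in $\Gamma_R$. Suppose that the bound fails somewhere in $\Gamma_R\cap\{r\le t\}$, and choose such a point $(t_0,r_0)$ with $r_0$ minimal. Changing the sign of $u$ if necessary, we have $u(t_0,r_0)=u_*(r_0)$, and $|u|<u_*$ on the triangle
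$$\Sigma=\{0<r<r_0,\ |t-t_0|\le r_0-r\}.$$
Let $\Psi=r(u_*-u)$ and $\mathcal L=\partial_r^2-\partial_t^2+\kappa r^{-2}$. Since $F'(u_*)=\kappa r^{-2}$,
$$\mathcal L\Psi=r\int_u^{u_*}\big(F'(u_*)-F'(v)\big)\,dv>0\quad\text{on }\Sigma.$$

Let $P=P_{-\gamma}$ be the Legendre function. It solves $(y^2-1)P''+2yP'+\kappa P=0$, and Laplace's formula gives
$$P(y)=\frac1\pi\int_0^\pi\big(y+\sqrt{y^2-1}\cos\phi\big)^{-\gamma}d\phi>0\qquad(y\ge1).$$
The exponents of the equation at infinity are $-\gamma>\gamma-1$, so $P(y)+y|P'(y)|\lesssim y^{-\gamma}$. Put
$$\mathcal R=P(y),\qquad y=\frac{r^2+r_0^2-(t-t_0)^2}{2rr_0}.$$
We have $y_{rr}-y_{tt}=2y/r^2$ and $y_r^2-y_t^2=(y^2-1)/r^2$, so $\mathcal L\mathcal R=0$. Also $y\ge1$ on $\Sigma$, with equality on the two null sides. Thus $\mathcal R$ is the Riemann function of $\mathcal L$, and it is positive. Since $y\ge(r_0-|t-t_0|)/(2r)$ and $|y_r|\le2y/r$,
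$$\mathcal R+r|\partial_r\mathcal R|\lesssim r^\gamma(r_0-|t-t_0|)^{-\gamma}.$$

Let $\chi=\chi_0(r/\eps)\ge0$ be a smooth function that vanishes for $r\le\eps$ and equals $1$ for $r\ge2\eps$. Riemann's formula for $\chi\Psi$ and an integration by parts in $r$ give
$$2\Psi(t_0,r_0)=\iint_\Sigma\chi\mathcal R\,\mathcal L\Psi-\iint_\Sigma\Psi\,(2\chi'\partial_r\mathcal R+\chi''\mathcal R)+2\int_{\text{null sides}}\chi'\Psi\,dt.$$
This identity involves only the continuous functions $\Psi$ and $\mathcal L\Psi$, so it is justified by mollification. Since $|\Psi|\lesssim r^{1-m}$, the last two terms are $O(\eps^{\gamma-m})$ and $O(\eps^{1-m})$. Letting $\eps\to0$ gives $\Psi(t_0,r_0)>0$, a contradiction.

If $u_1=0$, the even extension of $u$ solves the equation in $\{|t|+r\le R\}$, and the same argument applies on that set.
\end{proof}

\begin{proposition}\label{prop:outer}
Let $\bu\in X$ be radial. If $T<\infty$, then
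\begin{equation}\label{H}
F'(u)\le\vartheta r^{-2}+M\ \text{ on }\{t\ge0,\ t+r<T\},\quad\text{for some }\vartheta<\tfrac14\text{ and }M\geq0. \tag{H}
\end{equation}
If $T=\infty$ and $\bu$ has compact support, then $|u|\le u_*$ outside a compact subset of $\{t\ge0,\ r>0\}$.
\end{proposition}

\begin{proof}
It remains to treat the region $t<r$. There $\psi=ru$ is $C^2$, by d'Alembert's formula. In the variables $\xi=t-r$ and $\zeta=t+r$, the equation reads $4\psi_{\xi\zeta}=\partial_\psi\Pi$, where
$$\Pi(r,\psi)=\frac{\mu\psi^2}{2r^2}+\frac{|\psi|^{p+1}}{(p+1)r^{p-1}}\ge0.$$
Since $\Pi$ decreases in $r$, we get $2\partial_\zeta(\psi_\xi^2)\le\partial_\xi[\Pi(r,\psi)]$. Integrate this over $\{t\ge0,\ \xi\le-\eps,\ \zeta\le\zeta_1\}$ with $\zeta_1<T$, and let $\eps\to0$ by dominated convergence. On $\xi=0$, Proposition \ref{prop:apriori} gives $\Pi\lesssim r^{-2m}$ with a constant independent of $\zeta_1$. Hence
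$$\int_{-\zeta_1}^0\psi_\xi^2(\xi,\zeta_1)\,d\xi\lesssim\int_0^{\zeta_1}(\psi_t-\psi_r)^2\big|_{t=0}\,dr+\zeta_1^{1-2m}.$$

If $T<\infty$, it follows that $\psi$ is bounded on $\{t\le r,\ t+r<T\}$. So $u$ is bounded on the part of this set where $r\ge T/4$. The remaining part lies in $\Gamma_{T/2}$, where $u$ is regular. This proves \eqref{H} with $\vartheta=\kappa$.

If the data are supported in $r\le R_0$, then $\psi=0$ for $\xi\le-R_0$. The estimate then gives $|u|\lesssim r^{-\frac12-m}=o(u_*)$ for $t\le r$ and $r$ large.
\end{proof}

\section{Extraction of the bubble}

Fix $b\in(\gamma,\frac12)$, and write $F_0=F_{b,0}$. Let $\cW$ be the set of radial solutions of $-\Delta W=F_0(W)$ on $r>0$ that are $O(r^{-1/2})$ at the origin. This set is invariant under scaling. Put
$$Q_h(r)=h^{-m/a}Q(h^{-1/a}r)\quad(0<h<\infty),\qquad Q_0=u_*,\qquad Q_\infty=0.$$
By Appendix \ref{app}, $r^mQ_h$ is a decreasing function of $hr^{-a}$. For some $\eps_Q>0$ we also have
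\begin{equation}\label{tail}
0\le u_*-Q_h\lesssim hr^{-\gamma},\qquad r^\gamma(u_*-Q_h)=h\big(1+O((hr^{-a})^{\eps_Q})\big)\quad\text{if }h\le r^a.
\end{equation}
In particular $\pm Q_h\in\cW$.

\begin{lemma}\label{lem:order}
The difference of two distinct elements of $\cW$ never vanishes, and it is unbounded near $r=0$. Consequently, if $W\in\cW$ and $|W|\le u_*$ at one radius, then $W=\pm Q_h$ for some $h\in[0,\infty]$.
\end{lemma}

\begin{proof}
The difference $Y$ solves $-\Delta Y=VY$ with $\mu\le r^2V\le k_b$. Let $\cN_1$ be the Dirichlet Green operator of the ball $\{r<r_1\}$. Since $Y=O(r^{-1/2})$, we have $Y=Y(r_1)+\cN_1(VY)$ in this ball. If $Y(r_1)=0$, then $\sup r^{1/2}|Y|\le4k_b\sup r^{1/2}|Y|$ there, so $Y\equiv0$. If $Y>0$, then $Y\ge Y(r_1)$, and hence $Y\ge\mu Y(r_1)\log(r_1/r)$. For the last claim, note that the values $\pm Q_h(r)$ fill the interval $[-u_*(r),u_*(r)]$.
\end{proof}

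The next lemma replaces the retarded potential by the Newton potential.

\begin{lemma}\label{lem:freeze}
Let $B=\{r<r_0\}$ with $r_0\le\frac1{20}$. Let $0<\eta\le1$ and $s,s'\in(0,1)$ with $s'\ne\eta$. Suppose that on $D(1,1+2r_0)$
$$|f|\le r^{-2-s},\qquad|f^\theta-f|\le(1-\theta)^\eta r^{-2-s'}\quad(\tfrac12\le\theta\le1).$$
Then $|Gf(1,\cdot)-\cN(1_Bf(1,\cdot))|\lesssim1+r^{\eta-s'}$ on $B$.
\end{lemma}

\begin{proof}
Fix $x\in B$. The points $y\notin B$ contribute $O(1)$ to $Gf(1,x)$. For $y\in B$ put $\theta=1-|x-y|$ and $Y=y/\theta$, so that $f(\theta,y)=\theta^{-m-2}f^\theta(1,Y)$.

The map $y\mapsto Y-y=y|x-y|/\theta$ has Lipschitz constant less than $\frac12$, and its derivative is $O(|x-y|+|y|)$. Also $|x-Y|=|x-y|(1+O(|y|))$. Therefore
$$\frac{f(\theta,y)}{|x-y|}=\frac{f(1,Y)}{|x-Y|}\Big|\det\frac{\partial Y}{\partial y}\Big|+O\Big(\frac{|x-y|^{\eta-1}}{|y|^{2+s'}}+\frac1{|y|^{2+s}}+\frac1{|x-y||y|^{1+s}}\Big).$$
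The error integrates over $B$ to $O(1+|x|^{\eta-s'})$. The map $y\mapsto Y$ is injective and $\frac12B\subset Y(B)\subset2B$. So replacing $Y(B)$ by $B$ in the main term costs $O(1)$.
\end{proof}

\begin{lemma}\label{lem:ell}
Let $B$ be a ball centered at $0$. Let $U$ be continuous on $B\setminus\{0\}$, with $|U|\lesssim r^{-1/2}$ and $|U-\cN(1_BF_0(U))|\le K$ on $B$. Then there is a unique $W\in\cW$ such that $U-W$ is bounded, and $|U-W|\le(4+\mu^{-1})K$ on $B$.
\end{lemma}

\begin{proof}
We first show that $U$ is almost radial. Let $\rho$ be the reflection in a plane $x\cdot e=0$, where $|e|=1$. Let $\cN_+$ be the Dirichlet Green operator of the half-space $x\cdot e>0$. On the half-ball, $Y=|U-U\circ\rho|$ satisfies
$$Y\le2K+k_b\,\cN_+(1_Br^{-2}Y).$$
The function $\log(1+x\cdot e/r)$ is nonnegative in the half-space, and its Laplacian is $-r^{-2}$. Hence $\cN_+(r^{-2})\le\log2<1$. Also $k_b\cN_+(r^{-5/2})\le4k_br^{-1/2}$, and $4k_b<1$. Iteration gives $Y\le2K\sum_{j\ge0}4^{-j}\le3K$. Any two points of a sphere are exchanged by such a reflection, so $|U-\bar U|\le3K$.

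Let $W_1$ be the spherical mean of $\cN(1_BF_0(U))$. Then $|U-W_1|\le4K$, and $-\Delta W_1=F_0(W_1)+g$ with $|g|\le Kr^{-2}$. The operator
$$Jf(r)=r^{-1/2}\int_0^r\log(r/r')\,r'^{3/2}f(r')\,dr'$$
is a positive right inverse of $\Delta+\frac1{4r^2}$ on radial functions, and $J(r^{-2})=4$. So $W=W_1+Z$ solves the stationary equation provided that
$$Z=J\Big(\frac Z{4r^2}-F_0(W_1+Z)+F_0(W_1)+g\Big).$$
Since $\mu\le r^2F_0'\le\frac14$, the right side is a contraction in the supremum norm, with constant $1-4\mu$. Its fixed point satisfies $|Z|\le K/\mu$. The solution $W$ extends to all $r>0$ because $F_0$ is Lipschitz in $u$. Uniqueness follows from Lemma \ref{lem:order}.
\end{proof}

\begin{proposition}\label{prop:struct}
Fix $M\ge0$. For each $\bu\in X$ and $t>0$ there is a unique $W_{\bu}(t)\in\cW$ such that
$$|\tu(t,x)-W_{\bu}(t,r)|\le C\qquad(0<r\le r_0).$$
The constants $C$ and $r_0$ are uniform for $\bu$ in bounded sets and $t$ in compact subsets of $(0,\infty)$. The value $W_{\bu}(t,1)$ is continuous in $(t,\bu)$.
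\end{proposition}

\begin{proof}
Rescale so that $t=1$. By Lemma \ref{lem:trunc}, a constant multiple of $f=F_{b,M}(\tu)$ satisfies the hypotheses of Lemma \ref{lem:freeze} with $\eta=1$ and $s=s'=\frac12$. The functions $u_L$ and $\cN(1_B(F_{b,M}-F_0)(\tu))$ are bounded. So Lemma \ref{lem:ell} applies to $U=\tu(1,\cdot)$.

If $(t_n,\bu_n)\to(t,\bu)$, then the functions $W_{\bu_n}(t_n)$ are locally uniformly bounded solutions of the stationary ODE on $(0,r_0)$. They are therefore precompact in $C^1_{\rm loc}$. Every limit is within $C$ of $\tu(t)$, so it equals $W_{\bu}(t)$.
\end{proof}

The same argument gives decay for large times.

\begin{lemma}\label{lem:decay}
Let $g$ be continuous for $r\neq0$, and suppose that on $[0,\infty)\times\R^3$
$$|g|+\frac{|g_\theta-g|}{1-\theta}\le K(t+r)^{-1/2}\qquad(\tfrac12\le\theta<1).$$
Then the solution of $v=g+GF_0(v)$ satisfies $r^m|v(t,x)|\lesssim Kt^{m-\frac12}$ for $t\ge t_0(K)$. The hypothesis holds for $g=u_L$ if $\bu\in X$ has compact support.
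\end{lemma}

\begin{proof}
Rescaling the time $t$ to $1$ replaces $K$ by $\eps=Kt^{m-1/2}$. The equation is a contraction for the norm $\sup r^{1/2}|v|$. Hence $|v|+|v_\theta-v|/(1-\theta)\lesssim\eps r^{-1/2}$, which proves the claim for $r\ge\frac1{40}$.

By Lemmas \ref{lem:freeze} and \ref{lem:ell}, there is $W\in\cW$ with $|v(1,\cdot)-W|\lesssim\eps$ for $r<\frac1{20}$. In particular $|W(\frac1{40})|\lesssim\eps$. If $\eps$ is small, then $W=\pm Q_h$. Since $r^mQ_h$ increases in $r$, we get $r^m|W|\lesssim\eps$ for $r\le\frac1{40}$.

The last assertion holds because $u_L$ and $Su_L$ are free waves with compactly supported data, and so are $O((1+t+r)^{-1})$.
\end{proof}

\section{The blow-up rate}

Fix $\eta\in(0,m)$ with $\gamma+a\eta<\frac12$, and put $q=\frac{a+\gamma}2\in(a,\gamma)$.

\begin{proposition}\label{prop:rate}
There is $\eps_0=\eps_0(\alpha,p)>0$ with the following property. Suppose that $u=\tu$ solves \eqref{NLW} on $D=D(\tau,R)$, where $R\ge\tau+\delta$ and $\delta>0$, and that $|u|\le u_*+C_0$ there. Suppose that $W_{\bu}(t_0)=u_*$ for some $t_0\in[\delta,\tau]$. Then there is $c\ge0$ such that, for $t\le\tau$ close to $t_0$,
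$$W_{\bu}(t)=Q_{h(t)},\qquad h(t)=c\,(t_0-t)+O(|t-t_0|^{1+\eps_0}).$$
The constant and the size of the neighborhood depend only on $\alpha,p,b,M,R,\delta,C_0$ and a bound for $\|\bu\|_X$. If $t_0<\tau$, then $c=0$.
\end{proposition}

\begin{proof}
Let $s=\gamma+\eps$ and $s'=s+(a+\eps)\eta$, where $\eps\in(0,m)$ is so small that
\begin{equation}\label{exps}
s'<\tfrac12,\qquad s'<\gamma+q\eta.
\end{equation}

\emph{Step 1: the scaling derivative.} If $|v|\le u_*+C_0$, then $F'(v)\le\kappa r^{-2}+Cr^{m-2}$ on $D$. So Lemma \ref{lem:lin} applies to such potentials with every weight exponent in $(\gamma,\frac12]$.

The quotient $(u-u_\theta)/(1-\theta)$ solves a linear equation with a potential of this kind. Thus $|u_\theta-u|\lesssim(1-\theta)r^{-s}$. By dominated convergence in the Neumann series, the quotient converges as $\theta\uparrow1$ to the solution $z$ of
$$z=Su_L+G(F'(u)z),\qquad|z|\lesssim r^{-s}.$$
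It follows that $u_\theta-u=\int_1^\theta z_{\theta'}\,d\theta'/\theta'$ wherever both sides are defined.

Next, since $|F''(v)|\lesssim r^{m-2}$ for $|v|\le u_*+C_0$,
$$|F'(u_\theta)-F'(u)|\lesssim r^{-2}\min\{1,(1-\theta)r^{m-s}\}\lesssim(1-\theta)^\eta r^{-2-(a+\eps)\eta}.$$
The function $Su_L$ is $C^1$, and
$$z_\theta-z=(Su_L)_\theta-Su_L+G\big((F'(u_\theta)-F'(u))z_\theta\big)+G\big(F'(u)(z_\theta-z)\big).$$
So Lemma \ref{lem:lin} gives
\begin{equation}\label{holder}
|z_\theta-z|\lesssim|1-\theta|^\eta r^{-s'}.
\end{equation}
By scaling, this also holds for $1<\theta\le2$ at points with $(\theta t,\theta x)\in D$.

\emph{Step 2: the expansion of $z$ at time $t_0$.} By Step 1, Lemma \ref{lem:freeze} applies, after rescaling, to $f=F'(u)z$. Since $u(t_0)=u_*+O(1)$, we have $F'(u(t_0))=\kappa r^{-2}+O(r^{m-2})$. On a small ball $B$ we obtain
$$z(t_0)=\cN\big(1_B\kappa r^{-2}z(t_0)\big)+O(r^{\eps_1-\gamma}),\qquad\eps_1=\min\{m-\eps,\ \gamma+\eta-s'\}>0.$$
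The spherical mean $y$ of the first term on the right satisfies $(\Delta+\kappa r^{-2})y=O(r^{\eps_1-\gamma-2})$. The homogeneous solutions are $r^{-\gamma}$ and $r^{\gamma-1}$, and the bound $|y|\lesssim r^{-s}$ excludes the second. Variation of constants from $r=0$ gives
\begin{equation}\label{zexp}
\bar z(t_0,r)=c_1r^{-\gamma}+O(r^{\eps_1-\gamma}),\qquad c_1=O(1).
\end{equation}

\emph{Step 3: matching.} Let $\theta t_0\le\tau$, with $d=|1-\theta|$ small. Put $W^\theta(r)=\theta^mW_{\bu}(\theta t_0,\theta r)$. By Proposition \ref{prop:struct}, $u_\theta(t_0)=W^\theta+O(1)$. Since $|u|\le u_*+C_0$, Lemma \ref{lem:order} gives $|W^\theta|\le u_*$. By \eqref{holder} and \eqref{zexp},
$$r^\gamma(u_*-W^\theta)(r)=-c_1\log\theta+O\big(r^\gamma+d\,r^{\eps_1}+d^{1+\eta}r^{\gamma-s'}\big).$$
Choose $r=d^{1/q}$. By $q<\gamma$ and \eqref{exps}, the error is $O(d^{1+\eps_2})$ for some $\eps_2>0$.

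In particular, $r^m(u_*-W^\theta)\lesssim d^{1-a/q}\to0$ at this radius. Hence $W^\theta=Q_{h'}$ with $h'r^{-a}$ small. Now \eqref{tail} gives first $h'\lesssim d$, and then $h'=c_1(1-\theta)+O(d^{1+\eps_0})$. Since $h(\theta t_0)=\theta^ah'$, the expansion follows with $c=c_1/t_0$.

Finally, $h\ge0$. Taking $t<t_0$ gives $c\ge0$. If $t_0<\tau$, taking $t>t_0$ gives $c\le0$.
\end{proof}

\section{The perturbed solutions}\label{sec:pert}

Let $\bu\in X$, not necessarily radial, satisfy $T=T(\bu)<\infty$ and \eqref{H}. Choose $b\in(\gamma,\frac12)$ and $M\ge1$ such that
\begin{equation}\label{margin}
F'(u)\le k_br^{-2}+M-1\qquad(t+r<T).
\end{equation}
Then $u=\tu$ in this cone. Given $\delta>0$ and $\bv\in X$, let $\tau_{\bv}$ be the first $t\in[\frac T2,T+\delta]$ at which $|W_{\bv}(t,1)|\ge u_*(1)$. If there is no such time, put $\tau_{\bv}=T+\delta$.

\begin{lemma}\label{lem:cont}
There are $\delta\in(0,\frac T4)$, $C_0$ and a neighborhood $\cU$ of $\bu$ such that the following hold for $\bv\in\cU$.
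\begin{enumerate}
\item[(i)] On $D(\tau_{\bv},T+2\delta)$, the function $\tv$ satisfies \eqref{inactive} and $|\tv|\le u_*+C_0$. It is a regular solution on $D(t,T+2\delta)$ for each $t<\tau_{\bv}$.
\item[(ii)] $T(\bv)\ge\tau_{\bv}$. If $\tau_{\bv}<T+\delta$, then $T(\bv)=\tau_{\bv}$ and $\bv\in\cB$.
\end{enumerate}
In particular, $\tau_{\bu}=T$ and $\bu\in\cB$.
\end{lemma}

\begin{proof}
Let $r_0$ and $C$ be given by Proposition \ref{prop:struct} for $t\in[\frac T2,2T]$ and $\|\bv-\bu\|_X\le1$. By Lemma \ref{lem:local}, nearby data have regular solutions $v$ on $\Gamma_{3T/4}$, with $|v|\le u_*+C_1$ for a fixed $C_1\ge C$. Since $k_b>\kappa$, there is $r_1\le\min\{r_0,\frac T4\}$ such that $|v|\le u_*+C_1$ implies \eqref{inactive} for $r\le r_1$.

By \eqref{margin} and continuity, we can choose $\delta$ and $\cU$ so that \eqref{inactive} holds for $\tv$ on $\Gamma_{T+2\delta}\cap\{r\ge r_1\}$, and for $v$ on $\Gamma_{3T/4}\cap\{r\ge r_1\}$. Then $v=\tv$ on $\Gamma_{3T/4}$. This covers the region $r\le r_1$, $t\le\frac T2$.

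Since $v$ is regular there, $|W_{\bv}(\frac T2)|<u_*$. By continuity and Lemma \ref{lem:order}, $|W_{\bv}(t)|\le u_*$ on $[\frac T2,\tau_{\bv}]$. So $|\tv|\le u_*+C$ for these $t$ and $r\le r_1$. On compact subintervals of $[\frac T2,\tau_{\bv})$ we have $|W_{\bv}|\le Q_h\lesssim r^{-\sigma}$ for some $h>0$. This proves (i) and the inequality $T(\bv)\ge\tau_{\bv}$.

Suppose that $\tau_{\bv}<T+\delta$. Then $\tv(\tau_{\bv})=\pm u_*+O(1)$ near the origin. A regular solution on a cone $\Gamma_R$ with $\tau_{\bv}<R<T+2\delta$ would agree with $\tv$ for $t<\tau_{\bv}$, and hence for $t=\tau_{\bv}$. This is impossible, so $T(\bv)=\tau_{\bv}$. Lemma \ref{lem:trunc}(iii) and Propositions \ref{prop:struct} and \ref{prop:rate} now give $\bv\in\cB$, with $\lambda=h^{-1/a}$.

For $\bv=\bu$ we have $\tau_{\bu}\le T<T+\delta$, which gives the last assertion.
\end{proof}

Conversely, \eqref{profile} and $Q<u_*$ imply \eqref{H}. Therefore
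\begin{equation}\label{char}
\cB=\{\bu\in X:\ T<\infty\text{ and \eqref{H} holds}\}.
\end{equation}

\begin{proposition}\label{prop:hopf}
Let $\bu\in\cB$ with $\iota=1$, and put $\bu^\eps=(u_0+\eps,u_1)$. For small $\eps>0$ we have $\bu^\eps\in\cB$ and $T(\bu^\eps)<T$. If $c=0$, then $(T(\bu^\eps)-T)/\eps\to-\infty$ as $\eps\downarrow0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a subsolution.} Let $V_0=\mu r^{-2}+pu_+^{p-1}$ on $D=D(T,T+2\delta)$, and extend $V_0$ by zero. Near $(T,0)$, \eqref{profile}, \eqref{rate} and \eqref{tail} give $u\ge u_*(1-C(T-t)r^{-a}-Cr^m)$. Since $V_0\ge0$ and $\eta<m$,
\begin{equation}\label{Vlow}
r^2V_0\ge\kappa-C(T-t)^\eta r^{-a\eta}-Cr^\eta.
\end{equation}
If $C$ is large, the right side is negative outside a small neighborhood of $(T,0)$. So \eqref{Vlow} holds on all of $(-\infty,T]\times\R^3$.

Choose $s<\gamma$ with $s>\max\{\gamma-a\eta,\ q,\ \gamma-q\eps_0\}$, and put $s'=s+a\eta\in(\gamma,\frac12)$. Then $k_s<\kappa<k_{s'}$ and $s>\eta$. Define
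$$\varphi=r^{-s}-L(T-t)^\eta r^{-s'}.$$
Since $\varphi\le\varphi_+\le r^{-s}$, \eqref{Vlow} yields
$$V_0\varphi_+\ge\kappa r^{-2-s}-(\kappa L+C)(T-t)^\eta r^{-2-s'}-Cr^{-2-s+\eta}.$$
Integrate this against the retarded kernel over the whole backward cone, including negative times. We use $(T-t+|x-y|)^\eta\le(T-t)^\eta+|x-y|^\eta$ and $\int|x-y|^{\eta-1}|y|^{-2-s'}dy=Cr^{\eta-s'}$. On $D$ we obtain
$$G(V_0\varphi_+)\ge\frac\kappa{k_s}r^{-s}-\frac{\kappa L+C}{k_{s'}}(T-t)^\eta r^{-s'}-C_L\big(r^{\eta-s'}+r^{\eta-s}\big).$$
Fix $L$ so large that $\kappa L+C\le k_{s'}L$. Since $\kappa>k_s$ and $\eta-s'>-s$, the right side is at least $\varphi-C_2$ for some $C_2>0$. Thus $\varphi_+\le C_2+G(V_0\varphi_+)$ on $D$.

\emph{Step 2: comparison.} Write $\tau_\eps=\tau_{\bu^\eps}$. On $D(\min\{\tau_\eps,T\},T+2\delta)$, the difference $y=u^\eps-u$ solves $y=\eps+G(Vy)$, where $V=\int_0^1F'(u+\varsigma y)\,d\varsigma\ge0$. By Lemma \ref{lem:lin}, $y\ge0$. Hence $V\ge V_0$, and the same lemma gives $y\ge\eps\varphi_+/C_2$.

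On the other hand, $u^\eps\le u_*+C_0$. So for $t\le\min\{\tau_\eps,T\}$ near $T$ and for small $r$,
\begin{equation}\label{squeeze}
\eps\varphi(t,r)\lesssim h(t)r^{-\gamma}+1,
\end{equation}
where $h=\lambda^{-a}$ belongs to $u$ and $h(T)=0$. At $t=T$ this fails as $r\to0$. Hence $\tau_\eps<T$, and Lemma \ref{lem:cont} gives the first assertion.

Suppose now that $c=0$, and that $\tau_\eps\ge T-N\eps$ for a fixed $N>0$ along a sequence $\eps\to0$. Take $t=T-N\eps$ and $r=\eps^{1/q}$ in \eqref{squeeze}. Since $q>a$, we have $\varphi\ge\frac12r^{-s}$ at this point. We get
$$1\lesssim\eps^{\eps_0-(\gamma-s)/q}+\eps^{s/q-1}\to0,$$
a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We use the following consequence of the Denjoy--Young--Saks theorem \cite[Chapter IX, \S4]{Saks}: for an arbitrary function $\R\to\R$, the set of points at which it has an infinite one-sided derivative has measure zero. We apply it to
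\begin{equation}\label{line}
\eps\mapsto\arctan T(u_0+\eps,u_1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) If $T<\infty$, then $\bu\in\cB$ by Proposition \ref{prop:outer} and \eqref{char}.

Let $T=\infty$, with compactly supported data. By Proposition \ref{prop:outer}, $f=F(u)-F_0(u)$ has compact support in $\{t\ge0,\ r>0\}$. On each cone $u$ equals a truncated solution, so $f^\theta-f=O(1-\theta)$ by Lemma \ref{lem:trunc}(ii). The retarded potential of a bounded compactly supported function is $O((1+t+r)^{-1})$. Therefore Lemma \ref{lem:decay} applies to $u=(u_L+Gf)+GF_0(u)$.

(b) Let $\bu\in\cO$ with $\iota=1$, and let $\bv_n\to\bu$. We use Lemma \ref{lem:cont} and write $\tau_n=\tau_{\bv_n}$. The continuity in Proposition \ref{prop:struct} gives $\liminf\tau_n\ge T$.

Suppose that $\tau_n\ge T+\delta'$ along a subsequence, for some $\delta'>0$. Passing to the limit, $\tu$ satisfies \eqref{inactive} and $|\tu|\le u_*+C_0$ on $D(T+\delta',T+2\delta)$. Proposition \ref{prop:rate} with $t_0=T$ then gives $c=0$, a contradiction.

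Hence $\tau_n\to T$. For large $n$ we therefore have $\bv_n\in\cB$ and $T(\bv_n)=\tau_n$, and the sign is $+1$ by continuity of $W$. Proposition \ref{prop:rate} gives
$$h_n(t)=c_n(\tau_n-t)+O\big((\tau_n-t)^{1+\eps_0}\big)$$
uniformly in $n$. For fixed $t<T$ near $T$ we have $h_n(t)\to h(t)$. Thus $\limsup|c_n-c|\lesssim(T-t)^{\eps_0}$. Letting $t\to T$ shows that $c_n\to c>0$.

(c) By Proposition \ref{prop:hopf} and the symmetry $u\mapsto-u$, the function \eqref{line} has an infinite one-sided derivative at each $\eps$ for which $(u_0+\eps,u_1)\in\cB\setminus\cO$. These $\eps$ form a null set. The remaining claims follow from the first assertion of Proposition \ref{prop:hopf} and from (a).

(d) For constant data $(\eps,0)$ with $\eps\ne0$, Proposition \ref{prop:apriori} gives $|\eps|<u_*(r)$ for $r<T$. So $T<\infty$. By (a) and (c), $(\eps,0)\in\cO$ for almost every $\eps$. By scaling and a change of sign, this holds for all $\eps\ne0$.

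Now fix a nonzero radial $\phi\in C_c^\infty(\R^3)$, and put $T_\eps=T(\eps\phi,0)$. As before, $T_\eps<\infty$ for large $\eps$. Let $\eps_*=\inf\{\eps>0:T_\eps<\infty\}$. By Proposition \ref{prop:apriori}, each of these solutions satisfies $|u|<u_*$ in its cone, so it solves the equation with nonlinearity $F_0$ there.

By Lemma \ref{lem:decay}, there is $t_1$ such that $|u|\le\frac12u_*$ in the cone for $t\ge t_1$ and $\eps\le\eps_*+1$. If $T_\eps<\infty$, then \eqref{profile} gives $|u|/u_*\to1$ along $r=\frac12(T_\eps-t)$. Thus for these $\eps$, either $T_\eps=\infty$ or $T_\eps\le t_1$. By lower semicontinuity, $T_{\eps_*}\le t_1$. In particular $\eps_*>0$, and $\bu=(\eps_*\phi,0)$ belongs to $\cB$.

Apply Lemma \ref{lem:cont} to this $\bu$. The solutions with $\eps<\eps_*$ are global and satisfy $|u|<u_*$, so in the limit $|\tu|\le u_*$ on $[0,\infty)\times\R^3$. Since $M\ge1$, we can shrink $\cU$ so that $\tv$ satisfies \eqref{inactive} on $\{t\le T+\delta,\ r\ge\delta\}$ for all $\bv\in\cU$. Consider the open set
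$$\{\bv\in\cO\cap\cU:\ T(\bv)<T\}.$$
For $\bv$ in this set, $\tv$ solves \eqref{NLW} on $[0,T(\bv)]\times\R^3$. It is regular for $t<T(\bv)$ and bounded away from the axis. Let $\chi\in C_c^\infty(\R^3)$ equal $1$ for $r\le T+2\delta$. By (c), Proposition \ref{prop:hopf} and finite speed of propagation, the set contains $(\eps_*\phi+\iota\eps\chi,0)$ for almost every small $\eps>0$.
\end{proof}

\section{Instability below the Joseph--Lundgren exponent}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\bu\in\cB'$ have the limit $+Q$, and put $\bu^\eps=(u_0+\eps,u_1)$. As in Section \ref{sec:proof}, it suffices to show that $(T(\bu^\eps)-T)/\eps\to-\infty$ as $\eps\downarrow0$.

\emph{Step 1: an unstable mode.} Put $V_Q=F'(Q)$. There is $\chi\in C_c^\infty(\R^3\setminus\{0\})$ with $\int|\nabla\chi|^2<\int V_Q\chi^2$. For $p>5$ this follows from $r^2V_Q\to\kappa>\frac14$ at infinity and the optimality of Hardy's constant. For $p=5$ it follows by density from $\int(|\nabla Q|^2-V_QQ^2)=-4\int Q^6$.

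Let $\Omega\subset\R^3\setminus\{0\}$ be a closed annulus containing the support of $\chi$. By the Cauchy--Schwarz inequality,
$$\langle V_Q\chi,\cN(V_Q\chi)\rangle\ge\frac{\langle V_Q\chi,\chi\rangle^2}{\|\nabla\chi\|_2^2}>\langle V_Q\chi,\chi\rangle.$$
So the compact operator $V_Q^{1/2}\cN V_Q^{1/2}$ on $L^2(\Omega)$ has top eigenvalue $\Lambda>1$. Its kernel is positive. Hence there is a continuous $\phi>0$ on $\Omega$ with $\cN(1_\Omega V_Q\phi)=\Lambda\phi$.

\emph{Step 2: growth.} Let $V_0=\mu r^{-2}+pu_+^{p-1}$, and let $z\ge1$ solve $z=1+G(V_0z)$ in $\{t+r<T\}$. Since $\lambda^{-1}=o(T-t)$, for $t$ near $T$ we can define
$$Z(t)=\min_{y\in\Omega}\frac{z(t,y/\lambda(t))}{\phi(y)}.$$
Let $\ell=\operatorname{diam}\Omega$ and $I_t=[t-\ell/\lambda(t),t]$. Uniformly for $t'\in I_t$ and $y\in\Omega$, we have
$$\lambda(t')/\lambda(t)\to1,\qquad\lambda(t)^{-2}V_0(t',y/\lambda(t))\to V_Q(y).$$
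In the integral $G(V_0z)$, keep only the points $y/\lambda(t)$ with $y$ in a slightly smaller annulus. This gives $Z(t)\ge\Lambda'\min_{I_t}Z$ for some $\Lambda'>1$ and all $t$ near $T$.

In the variable $\varsigma=\int^t\lambda$, which tends to infinity, the interval $I_t$ has length at most $2\ell$. Induction gives $Z\gtrsim e^{c_0\varsigma}$ for some $c_0>0$. Since $d\log\lambda/d\varsigma=\lambda'/\lambda^2\to0$, we conclude that
\begin{equation}\label{growth}
Z(t)/\lambda(t)^{m+1}\to\infty.
\end{equation}

\emph{Step 3: conclusion.} Suppose that $T(\bu^\eps)\ge T-N\eps$ for a fixed $N>0$ along a sequence $\eps\to0$. As in Step 2 of Proposition \ref{prop:hopf}, $u^\eps\ge u+\eps z$ in $\{t+r<T-N\eps\}$.

Put $t=T-2N\eps$ and $\lambda=\lambda(t)$, so that $\eps\lambda\to\infty$. Fix an interior point $y_0$ of $\Omega$. On a small fixed space-time ball about $(0,y_0)$, consider
$$v(t',y)=\lambda^{-m}u^\eps(t+t'/\lambda,\,y/\lambda).$$
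The corresponding points lie in the cone above, and $u>0$ at them. By \eqref{growth}, $\inf v\to\infty$.

However, $\Box v\ge v^p$ on this ball. Test this inequality against $\chi_1^k$, where $\chi_1\ge0$ is a cutoff supported in the ball and $k\ge\frac{2p}{p-1}$ is an integer. H\"older's inequality gives $\int v^p\chi_1^k\lesssim(\int v^p\chi_1^k)^{1/p}$. So $\inf v$ is bounded, a contradiction.
\end{proof}

\appendix
\section{The stationary profile}\label{app}

We recall the phase-plane argument; compare \cite{MV}. Write $Q=r^{-m}v(\log r)$, $\omega=1-2m\ge0$ and $v_*=A^{1/(p-1)}$. The stationary equation becomes
$$v''+\omega v'-Av+|v|^{p-1}v=0.$$
The origin is a saddle with unstable exponent $m-\sigma$, and $Q$ corresponds to its positive unstable branch. For $p=5$ this branch is the homoclinic orbit, and $Q\in\dot H^1$. For $p>5$ the energy $\frac12v'^2-\frac A2v^2+\frac1{p+1}|v|^{p+1}$ decreases from $0$. Hence $v>0$ and $v\to v_*$.

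Now let $p_{JL}<p<p_*$. The branch starts in the triangle
$$0<v<v_*,\qquad0<v'<\tfrac\omega2(v_*-v).$$
On the side $v'=0$ we have $v''>0$. On the side $v'=\frac\omega2(v_*-v)$, concavity gives $Av-v^p\le(p-1)A(v_*-v)$, and therefore
$$\big(v'-\tfrac\omega2(v_*-v)\big)'\le\big((p-1)A-\tfrac{\omega^2}4\big)(v_*-v)=\big(\kappa-\tfrac14\big)(v_*-v)<0.$$
So the branch stays in the triangle. Thus $v$ increases to $v_*$, and $v_*-v\gtrsim r^{-\omega/2}$ for $r\ge1$.

The point $v_*$ is a stable node with exponents $-a$ and $-(\omega-a)$, where $a<\frac\omega2$. The lower bound excludes the faster exponent. Hence $v_*-v=Kr^{-a}(1+O(r^{-\eps}))$ for some $K,\eps>0$. Rescaling so that $K=1$ gives the normalization of $Q$ and \eqref{tail}.

\begin{thebibliography}{DKM14}

\bibitem[Col18]{Col} C. Collot, \emph{Type II blow up manifolds for the energy supercritical semilinear wave equation}, Mem. Amer. Math. Soc. 252 (2018).

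\bibitem[DKM13]{DKM13} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem[DKM14]{DKM14} T. Duyckaerts, C. Kenig and F. Merle, \emph{Scattering for radial, bounded solutions of focusing supercritical wave equations}, Int. Math. Res. Not. (2014).

\bibitem[DS16]{DS} R. Donninger and B. Sch\"orkhuber, \emph{On blowup in supercritical wave equations}, Comm. Math. Phys. 346 (2016).

\bibitem[GIN18]{GIN18} T. Ghoul, S. Ibrahim and V. T. Nguyen, \emph{Construction of type II blowup solutions for the 1-corotational energy supercritical wave maps}, J. Differential Equations 265 (2018).

\bibitem[GIN19]{GIN19} T. Ghoul, S. Ibrahim and V. T. Nguyen, \emph{On the stability of type II blowup for the 1-corotational energy-supercritical harmonic heat flow}, Anal. PDE 12 (2019).

\bibitem[HR12]{HR} M. Hillairet and P. Rapha\"el, \emph{Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation}, Anal. PDE 5 (2012).

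\bibitem[HV94]{HV} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques}, C. R. Acad. Sci. Paris 319 (1994).

\bibitem[Jen17]{Jen} J. Jendrej, \emph{Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5}, J. Funct. Anal. 272 (2017).

\bibitem[JL23]{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).

\bibitem[Joh79]{John} F. John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979).

\bibitem[KaS07]{KaS} P. Karageorgis and W. Strauss, \emph{Instability of steady states for nonlinear wave and heat equations}, J. Differential Equations 241 (2007).

\bibitem[KMS20]{KMS} J. Krieger, S. Miao and W. Schlag, \emph{Non-corotational stable blowup for critical wave maps}, arXiv:2009.08843.

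\bibitem[KN15]{KN} J. Krieger and J. Nahas, \emph{Instability of type II blow up for the quintic nonlinear wave equation on $\R^{3+1}$}, Bull. Soc. Math. France 143 (2015).

\bibitem[KNS15]{KNS} J. Krieger, K. Nakanishi and W. Schlag, \emph{Center-stable manifold of the ground state in the energy space for the critical wave equation}, Math. Ann. 361 (2015).

\bibitem[KS14]{KS} J. Krieger and W. Schlag, \emph{Full range of blow up exponents for the quintic wave equation in three dimensions}, J. Math. Pures Appl. 101 (2014).

\bibitem[KST09]{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. 147 (2009).

\bibitem[LMZ22]{LMZ} X. Li, C. Miao and L. Zhao, \emph{Soliton resolution for the energy critical wave equation with inverse-square potential in the radial case}, arXiv:2201.12957.

\bibitem[MM11]{MM} H. Matano and F. Merle, \emph{Threshold and generic type I behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. 261 (2011).

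\bibitem[MV11]{MV} V. Moroz and J. Van Schaftingen, \emph{Existence, stability and oscillation properties of slow decay positive solutions of supercritical elliptic equations with Hardy potential}, arXiv:1108.4668.

\bibitem[RR12]{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).

\bibitem[RS10]{RS} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).

\bibitem[Sak37]{Saks} S. Saks, \emph{Theory of the Integral}, 2nd ed., Monografie Matematyczne 7, Warsaw, 1937.

\bibitem[Str88]{Str} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).

\bibitem[Wan24]{Wang} D. Wang, \emph{Construction of type II blow-up solutions for the energy-critical wave equation with an inverse-square potential in dimension 3}, arXiv:2412.01815.

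\end{thebibliography}

\end{document}
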